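\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\usepackage[all]{xy}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prob}{Problem}
\renewcommand{\theprob}{\Alph{prob}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathbb O}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\cM}{\mathcal M}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\bp}{\mathbf p}
\newcommand{\bk}{\mathbf k}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
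\newcommand{\Frac}{\operatorname{Frac}}

\title[Symmetry breaking operators from open orbits]
{Construction of all symmetry breaking operators from open orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For real reductive groups $G\supset G'$ with finite multiplicities, the open $G'$-orbits on the product of the two flag manifolds give holomorphic families of integral symmetry breaking operators. We prove that these families account for every symmetry breaking operator, in any rank and at any parameter: each is a subquotient of a finite sum of their jets. This includes the sporadic differential operators, which are not residues of a family between the given bundles. If tensoring with finite-dimensional representations is allowed, the scalar kernels suffice. More generally, every $K$-finite, $Z(\f g)$-finite function on a reductive real spherical space is a finite sum of derivatives of Eisenstein integrals. The proof combines invariant theory with the Laplace method.
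\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G\supset G'$ be real reductive groups, each the identity component of the real points of an algebraic group. Apart from finite-dimensional ones, \emph{representations} will be smooth admissible Fr\'echet representations of finite length and moderate growth. A \emph{symmetry breaking operator} is a continuous $G'$-homomorphism $T\colon\Pi\to\pi$ from a representation of $G$ to one of $G'$.

Let $P$ and $P'$ be minimal parabolic subgroups. By Kobayashi--Oshima \cite{KO}, the space $\Hom_{G'}(\Pi,\pi)$ is finite-dimensional for all irreducible $\Pi,\pi$ if and only if
\begin{equation}\label{PP}
G'\text{ has an open orbit on }G/P\times G'/P'.
\end{equation}
We assume \eqref{PP}. It holds, for instance, for the identity components of the pairs $(O(p+1,q),O(p,q))$, $(U(p+1,q),U(p,q))$ and $(GL(n+1,\R),GL(n,\R))$.

Each open orbit $\Omega$ carries a scalar kernel
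\[
\mathbf 1_\Omega\,|f_1|^{s_1}\cdots|f_r|^{s_r},
\]
where the $f_i$ are relative invariants. After normalization by gamma factors, it defines an entire family of symmetry breaking operators $\A_\Omega(s)\colon I(s)\to J(s)$ between spherical principal series. Multiplying the kernel by an invariant matrix-valued polynomial gives entire families $\A_{\Omega,\ell}(s)$ between vector-valued principal series. We call these the \emph{regular families}; precise definitions are in Chapter \ref{ch2}. The construction of all symmetry breaking operators is Stage C of Kobayashi's program \cite{K15}, and it leads to two questions.

\begin{prob}\label{A}
Can every symmetry breaking operator be constructed from the regular families?
\end{prob}

\begin{prob}\label{B}
Can it be constructed from the scalar families alone?
\end{prob}

For $(O(n+1,1),O(n,1))$, Kobayashi--Kubo--Pevzner \cite{KKP} classified the differential operators between differential forms and expressed them through Juhl's scalar operators. The nonlocal operators were classified by Kobayashi--Speh \cite{KS15,KS18}. The continuous families of differential operators are residues of regular families \cite{K18}. However, \cite{KKP} also contains isolated operators between bundles that admit no regular family at all. Such operators are called \emph{sporadic}, and P\'erez-Vald\'es \cite{PV} found infinitely many more. Thus residues between fixed bundles do not suffice.

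In higher rank, Frahm \cite{Fr} constructed the scalar families for the pairs \eqref{PP} and proved that they span at generic parameters. He also treated vector bundles for the multiplicity-one pairs. Singular parameters have been studied pair by pair; see \cite{DKP} for a recent example. Tensoring with finite-dimensional representations was used to construct operators in \cite{FO,KS18}.

We answer both problems affirmatively for all pairs \eqref{PP} and all representations. Two operations are needed.

The first is differentiation in the parameter. Write a family $\A(s)\colon I(s)\to J(s)$ in the compact pictures, so that the underlying spaces do not depend on $s$. Let $\mathcal O_\kappa$ be the ring of $\kappa$-jets of holomorphic functions at a point $s_0$. Taylor expansion of the group actions turns $I(s_0)\otimes\mathcal O_\kappa$ and $J(s_0)\otimes\mathcal O_\kappa$ into representations. Taylor expansion of $\A(s)$ gives a symmetry breaking operator between them, which we call a \emph{jet} of the family.

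The second operation is passage to subquotients.

\begin{defn}\label{def:sq}
A symmetry breaking operator $T\colon\Pi\to\pi$ is a \emph{subquotient} of $\mathbf T\colon\mathbf I\to\mathbf J$ if there are a closed $G$-submodule $\mathbf I_1\subset\mathbf I$, a closed $G'$-submodule $\mathbf J_2\subset\mathbf J$, a $G$-surjection $q$ and a $G'$-injection $j$ such that the following diagram commutes:
\[
\xymatrix{
\mathbf I\ar[d]_{\mathbf T}&\;\mathbf I_1\ar@{_{(}->}[l]\ar@{->>}[r]^{q}&\Pi\ar[d]^{T}\\
\mathbf J\ar@{->>}[r]&\mathbf J/\mathbf J_2&\;\pi.\ar@{_{(}->}[l]_{j}
}
\]
\end{defn}

We call $T$ \emph{reduced} if it has dense image and its kernel contains no nonzero closed $G$-submodule. A nonzero operator between irreducible representations is reduced. Any operator becomes reduced after replacing $\Pi$ by a quotient and $\pi$ by a submodule.

Here are the solutions to Problems \ref{A} and \ref{B}.

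\begin{thm}\label{thm:A}
Assume \eqref{PP}. Every reduced symmetry breaking operator is a subquotient of a finite direct sum of jets of regular families $\A_{\Omega,\ell}(s)$.
\end{thm}

\begin{thm}\label{thm:B}
Assume \eqref{PP}. Every reduced symmetry breaking operator is a subquotient of a finite direct sum of jets of the families
\[
\A_\Omega(s)\otimes\mathrm{id}_F\colon I(s)\otimes F\longrightarrow J(s)\otimes F,
\]
where $F$ ranges over the finite-dimensional representations of $G$.
\end{thm}

For disconnected groups, the theorems apply after restriction to the identity components.

\begin{example}
For $(SO_0(n+1,1),SO_0(n,1))$ with $n\ge3$ there are two open orbits. In flat coordinates their kernels are
\[
(x_n)_\pm^{\lambda+\nu-n}\,\bigl(|x'-y|^2+x_n^2\bigr)^{-\nu}.
\]
By Theorem \ref{thm:B}, these two kernels generate all symmetry breaking operators. The families in Theorem \ref{thm:A} connect only those bundles whose fibers have a common $SO(n-1)$-type.

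The sporadic operator $\mathrm{Rest}\circ d\colon\mathcal E^i(S^n)\to\mathcal E^{i+1}(S^{n-1})$ of \cite{KKP} shows the role of subquotients. It factors through the exact $(i+1)$-forms on $S^n$, and there it is the restriction map, which belongs to a continuous family.
\end{example}

Both theorems come from a result on homogeneous spaces, applied to $(G\times G')/\mathrm{diag}\,G'$. Let $H\subset G$ be a reductive subgroup such that $G/H$ is \emph{real spherical}, that is, $H$ has an open orbit on $G/P$. The precise setting is given in Section \ref{ss:setup}. The open orbits define regular families $A_{\Omega,\ell}(s)$ of $H$-invariant functionals on principal series $\varpi_s$. Let $K$ be a maximal compact subgroup of $G$ whose Cartan involution preserves $H$. For a $K$-finite vector $w$ in the compact picture, the function
\begin{equation}\label{Eis}
gH\longmapsto A_{\Omega,\ell}(s)\bigl(\varpi_s(g)^{-1}w\bigr)
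\end{equation}
is called an \emph{Eisenstein integral}.

\begin{thm}\label{thm:C}
Let $G/H$ be a real spherical space with $H$ reductive.
\begin{enumerate}
\item Every $K$-finite, $Z(\f g)$-finite smooth function on $G/H$ is a finite sum of derivatives in $s$ of Eisenstein integrals.
\item Let $\eta$ be a continuous $H$-invariant functional on a representation $V$, whose kernel contains no nonzero closed submodule. Then there are a finite sum $\mathbf I$ of jets of principal series, a sum $\xi\colon\mathbf I\to\C$ of derivatives of regular families, a closed submodule $\mathbf I_1\subset\mathbf I$, and a $G$-surjection $q\colon\mathbf I_1\to V$ such that $\eta\circ q=\xi|_{\mathbf I_1}$.
\end{enumerate}
\end{thm}

In particular, the discrete series for $G/H$ are obtained from Eisenstein integrals of the minimal parabolic subgroup.

Theorem \ref{thm:C} is a local counterpart of Franke's theorem on automorphic forms \cite{Fra}. For symmetric spaces, results of this kind are due to Helgason \cite{He}, van den Ban--Schlichtkrull \cite{BS} and Delorme--Souaifi \cite{DS}, and no novelty is claimed in that case. The spaces $(G\times G')/\mathrm{diag}\,G'$ are in general not symmetric. For real spherical spaces, Kuit--Sayag \cite{KuS} describe the invariant functionals at generic parameters. Kr\"otz--Schlichtkrull \cite{KrS} show that an irreducible $V$ as in (2) embeds in a suitable principal series. Theorem \ref{thm:C} recovers the functional itself, at every parameter.

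The theorems give a construction. They do not compute multiplicities or select a basis, and we obtain no uniform bound on the order of the jets.

Let us describe the proof. The Taylor series of $K$-finite functions at the base point of $G/H$ form the dual of a module $\cM$ over $Z(\f g)$; such series were used for symmetric spaces in \cite{BD}. We show that $\cM$ is finite and torsion-free over a polynomial subalgebra. As $s\to\infty$ in the region of convergence, the Eisenstein integrals concentrate at the maxima of $|f_1|^{s_1}\cdots|f_r|^{s_r}$. The Kempf--Ness theorem shows that these real maxima account for all the relevant complex points of the symbol of $\cM$. This implies that the Eisenstein integrals span the generic fibers of the dual of $\cM$. Torsion-freeness then leaves no room for further solutions at special parameters.

Chapter \ref{ch2} deduces the main theorems from an algebraic statement, Theorem \ref{thm:key}. Chapters \ref{ch3} and \ref{ch4} supply the geometry and the asymptotics, and Chapter \ref{ch5} proves Theorem \ref{thm:key}. Two lemmas on graded algebras are placed in the Appendix.

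\medskip
\noindent Notation: $\N=\{0,1,2,\dots\}$, $\N_+=\{1,2,\dots\}$. Lie algebras are real unless they carry the subscript $\C$. The algebras $U(\f g)$, $Z(\f g)$ and $S(\f g)$ are complex.

\section{Regular families and reduction of the main theorems}\label{ch2}

In this chapter we define the regular families and derive Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} from a single statement about Taylor series.

\subsection{Real spherical spaces and relative invariants}\label{ss:setup}

Let $H_\C\subset G_\C$ be connected complex reductive groups defined over $\R$. Let $G$ be the identity component of $G_\C(\R)$, and put $H:=G\cap H_\C$. Finite-dimensional representations of $G$ are understood to be algebraic representations of $G_\C$.

Fix a Cartan involution $\theta$ preserving $H$. Write $K=G^\theta$, $K_H=K\cap H$, $\f g=\f k+\f p$ and $\f h=\f k_H+\f p_H$. Let $G_u$ be the compact form of $G_\C$ with Lie algebra $\f k+\sqrt{-1}\f p$. Then $H_u:=G_u\cap H_\C$ is a compact form of $H_\C$. We identify $\f g$ with its dual by a $\theta$-invariant and $G$-invariant symmetric form $B$, negative definite on $\f k$ and positive definite on $\f p$. Set
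\[
\f q:=\f h^\perp,\qquad \f p_Z:=\f p\cap\f q .
\]

Let $P=MAN$ be a minimal parabolic subgroup with $M\subset K$ and $\f a\subset\f p$, and let $\rho$ be the half sum of the roots in $\f n$. We assume that some double coset $HgP$ is open. Then $G_\C$ has a unique open $(H_\C,P_\C)$-double coset $\OO$, and $G\cap\OO$ is the union of the finitely many open $(H,P)$-double cosets. The letter $\Omega$ denotes one of the latter.

Let $\mathcal R$ be the algebra of regular functions on $G_\C$ that are left $H$-invariant and right $N$-invariant. As an $MA$-module,
\begin{equation}\label{PW}
\mathcal R=\bigoplus_F\Hom_H(F,\C)\otimes F^N,
\end{equation}
where $F$ runs over the irreducible finite-dimensional representations. Each $F^N$ is irreducible under $\f m+\f a$. Let $\Gamma\subset\f a$ be the set of $A$-weights of $\mathcal R^M$. Let $\f a_Z$ be its real span, and $r:=\dim\f a_Z$.

\begin{lem}\label{lem:f}
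\begin{enumerate}
\item Each $A$-weight space of $\mathcal R^M$ is spanned by one function, which may be taken real on $G$.
\item If $\mu$ is an $A$-weight of $\mathcal R$, then $2\mu\in\Gamma$.
\item There are $f_1,\dots,f_r\in\mathcal R^M$, real on $G$, whose weights $\gamma_1,\dots,\gamma_r$ form a basis of $\f a_Z$, such that $\OO=\{f_i\ne0\}$ for each $i$. If $r=0$, then $\OO=G_\C$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The ratio of two such functions is constant on $\OO$. Each weight space is stable under $\phi\mapsto\phi^c$, where $\phi^c(g):=\overline{\phi(\bar g)}$.

(2) Take a nonzero finite-dimensional $M$-stable subspace of weight $\mu$, with a basis $\phi_j$ that is orthonormal for an $M$-invariant inner product. Then
\begin{equation}\label{sq}
\textstyle\sum_j\phi_j\phi_j^c
\end{equation}
is nonzero, $M$-invariant, and of weight $2\mu$.

(3) The $H_\C$-orbits in $G_\C$ are closed and $H_\C$ is reductive. Hence the ideal of $G_\C\setminus\OO$ contains nonzero $H$-invariants. These form a locally finite $P$-module, so the ideal meets $\mathcal R$ nontrivially. Then \eqref{sq} gives a nonzero weight vector $f_0\in\mathcal R^M$ in the ideal. It has no zero on the single double coset $\OO$. If $r=0$, it is constant. Otherwise, take elements of $\mathcal R^M$ whose weights form a basis of $\f a_Z$, and multiply them by a suitable common positive power of $f_0$.
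\end{proof}

\subsection{Regular families}

For $s=\sum s_i\gamma_i\in\f a_{Z,\C}$ with all $\operatorname{Re}s_i>0$, we define a continuous function on $G$ by
\[
\bk_\Omega(s):=\mathbf 1_\Omega\,|f_1|^{s_1}\cdots|f_r|^{s_r}.
\]
It satisfies $\bk_\Omega(s)(hgman)=a^s\,\bk_\Omega(s)(g)$.

\begin{fact}[\cite{At,BG}]\label{fact:At}
There is an entire function $\beta(s)$, without zeros where all $\operatorname{Re}s_i>0$, such that each $\beta(s)\bk_\Omega(s)|_K$ extends to an entire family of distributions on $K$.
\end{fact}

Indeed, $\Omega\cap K$ is a union of components of $\{f_1\cdots f_r\ne0\}$. After resolution of singularities, the integral against a test function becomes a finite sum of integrals of monomials over orthants. One takes for $\beta$ the product of the corresponding reciprocal gamma factors.

For an irreducible finite-dimensional representation $F$, let $I(F,s)$ be the principal series of smooth functions $w\colon G\to F^N$ with
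\[
w(gman)=a^{-s-2\rho}(ma)^{-1}w(g).
\]
We denote the left action of $G$ by $\varpi_s$, and write $I(s)$ when $F$ is trivial. For $\ell\in\Hom_H(F,\C)$, the \emph{regular family} is
\begin{equation}\label{reg}
A_{\Omega,\ell}(s)(w):=\beta(s)\int_K\ell\bigl(k\,w(k)\bigr)\,\bk_\Omega(s)(k)\,dk .
\end{equation}
The integrand, as a function on $G$, transforms by $a^{-2\rho}$. Therefore \eqref{reg} is $H$-invariant, first in the region of convergence and then for all $s$. The jets $I(F,s_0)\otimes\mathcal O_\kappa$ are induced from finite-dimensional $P$-modules, so they are representations in our sense. Derivatives of \eqref{reg} at $s_0$ of order at most $\kappa$ define continuous $H$-invariant functionals on them.

For a pair \eqref{PP}, we apply this to $G\times G'\supset\mathrm{diag}\,G'$. Then $F=F_1\boxtimes F_2$ and $s=(s',s'')$, and \eqref{reg} is an invariant bilinear form on $I(F_1,s')\times I'(F_2,s'')$, where $I'$ refers to $G'$. Since $K'$ is transitive on $G'/P'$, this form is given by a continuous operator
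\[
\A_{\Omega,\ell}(s)\colon I(F_1,s')\longrightarrow J(F_2,s''),
\]
where $J(F_2,s'')$ is the principal series contragredient to $I'(F_2,s'')$. These are the regular families of the Introduction. The family $\A_\Omega(s)$ corresponds to trivial $F$ and $\ell=1$.

\subsection{The module of Taylor coefficients}

Let $E$ be a finite-dimensional $K$-module. Put $\cU_E:=U(\f g)\otimes_{U(\f k)}E$, and let $\cM$ be its space of $(\f h,K_H)$-coinvariants. The algebra $U(\f g)^H$, which contains $Z(\f g)$, acts on $\cM$.

A \emph{datum} is a quadruple $\delta=(\Omega,F,\ell,\iota)$, with $\Omega,F,\ell$ as above and $\iota\in\Hom_M(E,F^N)$. The $K$-map that sends $v\in E$ to the function $k\mapsto\iota(k^{-1}v)$ extends to a $(\f g,K)$-map $w_\iota(s)\colon\cU_E\to I(F,s)$, polynomial in $s$. We obtain an entire family of linear forms on $\cM$:
\[
\Phi_\delta(s):=A_{\Omega,\ell}(s)\circ w_\iota(s).
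\]

\begin{thm}\label{thm:key}
There is a finite set $\Delta$ of data with the following property. Every linear form on $\cM$ that is annihilated by an ideal of finite codimension in $Z(\f g)$ is a finite linear combination of derivatives $\partial_s^\alpha\Phi_\delta(s_0)$, with $\delta\in\Delta$ and $s_0\in\f a_{Z,\C}$.
\end{thm}

The proof is completed in Chapter \ref{ch5}.

\subsection{Proof of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}

We admit Theorem \ref{thm:key} and use the Casselman--Wallach theorem.

\begin{fact}[{\cite{Ca}, \cite[Chap.~11]{Wa}}]\label{fact:CW}
Passage to $K$-finite vectors is an equivalence from the category of representations to that of Harish-Chandra modules. Closed submodules correspond to submodules, and every morphism has closed image.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:C}]
(1) Let $\psi$ be such a function, and let $E$ be the span of its $K$-translates. The form $u\otimes v\mapsto(uv)(H)$ on $\cU_E$ descends to $\cM$, and Theorem \ref{thm:key} applies to it. Hence some finite sum of derivatives of \eqref{Eis} has the same Taylor series as $\psi$ at the base point. Both functions are $K$-finite and $Z(\f g)$-finite, hence real analytic. They coincide because $G$ is connected.

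(2) Choose $E$ and a $(\f g,K)$-surjection $q_0\colon\cU_E\to V_K$. By Theorem \ref{thm:key}, we have $\eta q_0=\xi a$, where $a\colon\cU_E\to\mathbf I$ is a sum of jets of maps $w_\iota(s)$, and $\xi$ is as stated. The closure of $q_0(\ker a)$ is a submodule of $V$ killed by $\eta$, so it is zero. Thus $q_0$ factors through $a(\cU_E)$. Let $\mathbf I_1$ be the closure of $a(\cU_E)$ and apply Fact \ref{fact:CW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose surjections $q_1\colon\cU_{E_1}\to\Pi_K$ and $q_2\colon\cU_{E_2}\to(\pi^\vee)_{K'}$. Apply Theorem \ref{thm:key} to $G\times G'$, the module $E_1\boxtimes E_2$, and the form $\langle Tq_1u_1,q_2u_2\rangle$. By linearity we may assume that every $\iota$ is a tensor product $\iota_1\otimes\iota_2$. We get
\[
\langle Tq_1u_1,q_2u_2\rangle=\sum_i\partial_i\big|_{s=s_i}
\bigl\langle\A_i(s)\,w_{\iota_{1,i}}(s')u_1,\;w_{\iota_{2,i}}(s'')u_2\bigr\rangle .
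\]
Here the $\A_i$ are regular families, the $s_i$ are points of $\f a_{Z,\C}$, and the $\partial_i$ are constant coefficient operators of order at most some $\kappa$.

Let $\mathbf T\colon\mathbf I\to\mathbf J$ be the direct sum of the $\kappa$-jets of $\A_i$ at $s_i$. The jets of the $w_{\iota_{1,i}}$ define a $(\f g,K)$-map $a\colon\cU_{E_1}\to\mathbf I$. We define a $(\f g',K')$-map $c\colon\cU_{E_2}\to\mathbf J^\vee$ by
\[
\langle x,c(u_2)\rangle:=\sum_i\partial_i\big|_{s=s_i}\langle x_i(s),w_{\iota_{2,i}}(s'')u_2\rangle .
\]
Then
\begin{equation}\label{pair}
\langle Tq_1u_1,q_2u_2\rangle=\langle\mathbf T\,a(u_1),c(u_2)\rangle .
\end{equation}
Since $T$ is reduced, \eqref{pair} gives $\ker a\subset\ker q_1$ and $\ker c\subset\ker q_2$.

Let $\mathbf I_1$ be the closure of the image of $a$, and let $\mathbf J_2$ be the annihilator of the image of $c$. By Fact \ref{fact:CW}, $q_1$ induces a surjection $q\colon\mathbf I_1\to\Pi$, and the transpose of $q_2$ induces an injection $j\colon\pi\to\mathbf J/\mathbf J_2$. The diagram in Definition \ref{def:sq} commutes by \eqref{pair} and continuity.
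\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The map that sends $w$ to the function $g\mapsto g\,w(g)$ embeds $I(F_1,s')$ in $I(s')\otimes F_1$. The same construction for $G'$ gives, by duality, a surjection $J(s'')\otimes F_2^\vee\to J(F_2,s'')$. A nonzero $\ell$ is a $G'$-surjection $F_1\to F_2^\vee$. By \eqref{reg}, these maps exhibit $\A_{\Omega,\ell}(s)$ as a subquotient of $\A_\Omega(s)\otimes\mathrm{id}_{F_1}$. They do not depend on $s$ in the compact pictures, so they pass to jets. The subquotient relation is transitive and respects direct sums. Hence the assertion follows from Theorem \ref{thm:A}.
\end{proof}

\section{Critical points of the relative invariants}\label{ch3}

In this chapter we relate the maxima of the kernels on $K$ to the invariant theory of the $K_H$-module $\f p_Z$.

\subsection{Critical pairs}

Put $\Lambda:=\N_+\gamma_1+\dots+\N_+\gamma_r$, with $\Lambda=\{0\}$ if $r=0$. It is Zariski dense in $\f a_{Z,\C}$. For $\lambda=\sum n_i\gamma_i\in\Lambda$, set $f_\lambda:=\prod f_i^{n_i}$. Then $\OO=\{f_\lambda\neq0\}$.

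Under right translation, $f_\lambda$ is a highest weight vector of an irreducible representation. Denote this vector by $v_\lambda$. The stabilizer of $\C v_\lambda$ is a parabolic subgroup $Q_\C\supset P_\C$, with Levi subgroup $L_\C:=Z_{G_\C}(\lambda)$. In particular, $\OO$ is right $Q_\C$-stable. Take a $G_u$-invariant inner product with $\|v_\lambda\|=1$. Then
\begin{equation}\label{mom}
(Xv_\lambda,v_\lambda)=B(X,\lambda)\qquad(X\in\f g_\C).
\end{equation}

We use logarithmic derivatives as in Knop's work \cite{Kn}. For $g\in\OO$, define a linear map $\nu_g\colon\f a_{Z,\C}\to\f q_\C$ by
\[
B(\nu_g(\gamma_i),X)=\frac d{dt}\Big|_{t=0}\log f_i(\exp(tX)g).
\]
The semi-invariance of $f_i$ gives $\nu_g(\mu)\in\Ad(g)(\mu+\f n_\C)$. Since $g\in\OO$, we have $\f q_\C\cap\Ad(g)\f n_\C=0$. Therefore
\begin{equation}\label{nu}
\{\nu_g(\mu)\}=\f q_\C\cap\Ad(g)(\mu+\f n_\C),\qquad
\nu_{hgp}=\Ad(h)\nu_g\quad(h\in H_\C,\ p\in P_\C).
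\end{equation}

\begin{defn}
A pair $(\lambda,k)\in\Lambda\times K$ is \emph{critical} if $k\in\OO$ and $\Ad(k)\lambda\in\f p_Z$.
\end{defn}

For a critical pair, \eqref{nu} gives $\nu_k(\lambda)=\Ad(k)\lambda$. Every $\lambda\in\Lambda$ occurs in a critical pair. Indeed, let $k$ maximize $|f_\lambda|$ on $K$. Then $\nu_k(\lambda)$ is real and orthogonal to $\f k$. So it lies in $\f p\cap\Ad(k)(\lambda+\f n)=\{\Ad(k)\lambda\}$.

\subsection{Local structure at a critical pair}

The group $k^{-1}Hk$ is again $\theta$-stable, so in studying one critical pair we may assume $k=1$. The next lemma is a form of the local structure theorem \cite{KKS}; we prove the version that we need. Put $L:=G\cap L_\C$, $N_L:=N\cap L$, and $L_0:=Z_{G_\C}(\f a)$.

\begin{lem}\label{lem:LST}
Suppose $(\lambda,1)$ is critical.
\begin{enumerate}
\item $H_\C\cap Q_\C=H_\C\cap L_\C$, and this group contains $N_{L,\C}$.
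\item Restriction identifies $\mathcal R[1/f_\lambda]$ with the coordinate ring of the affine variety $(H_\C\cap L_0)\backslash L_0$.
\item $\f a_Z$ is the orthogonal complement of $\f a\cap\f h$ in $\f a$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) As $f_\lambda$ is $Q_\C$-semi-invariant, $\nu_g(\lambda)$ depends only on $gQ_\C$. So for $h\in H_\C\cap Q_\C$ we have $\Ad(h)\lambda=\nu_h(\lambda)=\lambda$. This proves the equality.

The group $H_L:=H_\C\cap L_\C$ is stable under the conjugation defining $G_u$, hence reductive. From $L_\C\subset\OO$ and the equality just proved, we obtain $L_\C=H_L(P_\C\cap L_\C)$.

Let $W\subset\C[H_L\backslash L_\C]$ be an irreducible submodule, and let $\mu$ be the $A$-weight of $W^{N_L}$. Applying \eqref{sq} to $W^{N_L}$ gives a nonzero function on $L_\C$ of weight $2\mu$. It is left $H_L$-invariant and right $(P_\C\cap L_\C)$-semi-invariant, so it has no zero. By Rosenlicht's theorem, a regular function without zeros on a connected algebraic group is a multiple of a character. Thus $\mu$ vanishes on $\f a\cap[\f l,\f l]$.

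By $\f{sl}_2$-theory, $\theta\f n_L$ then kills $W^{N_L}$. Hence $W^{N_L}$ is $\f l$-stable and equals $W$. So $N_L$ acts trivially on the affine variety $H_L\backslash L_\C$, which gives $N_{L,\C}\subset H_L$.

(2) By (1), $H_\C\cap P_\C=(H_\C\cap L_0)N_{L,\C}$. The assertion follows from $\C[\OO]=\C[G_\C][1/f_\lambda]$. The quotient is affine because $H_\C\cap L_0$ is reductive, for the same reason as $H_L$.

(3) The weights $\gamma_i$ vanish on $\f a\cap\f h$ because $f_i(1)\ne0$. Conversely, suppose $X\in\f a$ is orthogonal to $\f a_Z$. It kills $\mathcal R[1/f_\lambda]$ by Lemma \ref{lem:f}~(2). Hence $X\in\f h$ by (2).
\end{proof}

\begin{lem}\label{lem:crit}
Let $(\lambda,k)$ be critical, $\Omega:=HkP$, and $M_H:=M\cap k^{-1}Hk$.
\begin{enumerate}
\item The function $|f_\lambda|$ attains its maximum on $\Omega\cap K$ exactly on $K_HkM$.
\item The $K_H$-orbit of $\Ad(k)\lambda$ has dimension $\dim\f p_Z-r$.
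\item For each nonzero $v\in E^{M_H}$, there is a datum $(\Omega,F,\ell,\iota)$ with $\ell(k\,\iota(v))\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $k=1$.

(1) Write $k_1\in\Omega\cap K$ as $k_2\exp(X)man$, with $k_2\in K_H$ and $X\in\f p_H$. Comparing the norms of $k_1v_\lambda$ and $v_\lambda$ gives
\[
|f_\lambda(k_1)|=|f_\lambda(1)|\,/\,\|\exp(X)v_\lambda\| .
\]
The function $t\mapsto\|\exp(tX)v_\lambda\|^2$ is a positive combination of real exponentials. Its derivative at $0$ vanishes by \eqref{mom}. So $\|\exp(X)v_\lambda\|\ge1$, with equality only if $Xv_\lambda=0$. In that case $k_1\in K_H(K\cap L)$.

It remains to see that $K\cap L=(K_H\cap L)M$. The real flag manifold $(K\cap L)/M$ of $L$ is connected. Moreover $\f k\cap\f l=\f m+(1+\theta)\f n_L$, and $\f n_L\subset\f h$. Hence the orbit of $K_H\cap L$ through the base point is open and closed.

(2) We have $\f h+\f l+\f n=\f g$. By Lemma \ref{lem:LST}~(1), it follows that
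\[
\dim\f h-\dim(\f h\cap\f l)=\dim\f p-\dim(\f p\cap\f l).
\]
Therefore
\[
\dim\f k_H-\dim(\f k_H\cap\f l)=\dim\f p_Z-\bigl(\dim(\f p\cap\f l)-\dim(\f p_H\cap\f l)\bigr).
\]
Now $\f p\cap\f l=\f a\oplus(1-\theta)\f n_L$ and $\f n_L\subset\f h$. So the last bracket equals $\dim\f a-\dim(\f a\cap\f h)=r$.

(3) The restrictions to $M$ of the functions in $\mathcal R$ form an algebra of $M$-finite functions on $M_H\backslash M$. It is stable under translation and complex conjugation. It separates points by Lemma \ref{lem:LST}~(2), since $f_\lambda$ is constant on $M$ and $M\cap H_\C=M_H$. By the Stone--Weierstrass theorem, it contains all $M$-finite functions.

Take a $K$-invariant inner product on $E$. The $M$-map that sends $v'\in E$ to the function $m\mapsto(mv',v)$ therefore lifts to $\mathcal R$. By \eqref{PW}, $(mv',v)=\sum_i\ell_i(m\,\iota_i(v'))$ for suitable $F_i,\ell_i,\iota_i$. Now put $m=1$ and $v'=v$.
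\end{proof}

By (1), for fixed $\lambda$ the elements $k$ with $(\lambda,k)$ critical form finitely many double cosets $K_HkM$.

\subsection{Invariants of $\f p_Z$}

Choose homogeneous $p_1,\dots,p_r\in\C[\f g_\C]^{G_\C}$, of positive degrees $d_1,\dots,d_r$, with no common zero on $\f a_{Z,\C}\setminus\{0\}$. Put $\bp:=(p_1,\dots,p_r)$. The map $\bp\colon\f a_{Z,\C}\to\C^r$ is finite and surjective, so $\bp(\Lambda)$ is Zariski dense.

Let $R:=\C[y_1,\dots,y_r]$, graded by $\deg y_i=d_i$. We have maps of graded algebras
\[
R\longrightarrow\cJ:=\C[\f q_\C]^{H_\C}\big|_{\f p_{Z,\C}}\subset\cB:=\C[\f p_{Z,\C}]^{K_H},\qquad y_i\mapsto p_i .
\]

\begin{fact}[Kempf--Ness \cite{KN}]\label{fact:KN}
Let a complex reductive group act on a vector space, with an inner product invariant under a compact form. Call $x$ \emph{minimal} if $(Xx,x)=0$ for all $X$ in the Lie algebra. An orbit is closed if and only if it contains a minimal vector. The minimal vectors in a closed orbit form one orbit of the compact form.
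\end{fact}

We use the $G_u$-invariant inner product on $\f g_\C$ defined by $B$. Observe that
\begin{equation}\label{min}
x\in\f p_{Z,\C}\text{ is minimal for }(K_H)_\C\ \Longrightarrow\ x\text{ is minimal for }H_\C .
\end{equation}
Indeed, $[\f p_{H,\C},x]\subset\f k_\C$ is orthogonal to $x$. Below, a \emph{minimal vector} is an element of $\f p_{Z,\C}$ that is minimal for $(K_H)_\C$. Every real element of $\f p_Z$ is minimal.

\begin{prop}\label{prop:fin}
The map $R\to\cB$ is injective, and $\cB$ is a finite $R$-module.
\end{prop}

\begin{proof}
Let $\Sigma$ be the Zariski closure of $\{\Ad(k)\lambda:(\lambda,k)\text{ critical}\}$. By Lemma \ref{lem:crit}~(2), the fibers of $\bp\colon\Sigma\to\C^r$ over the dense set $\bp(\Lambda)$ have dimension at least $\dim\f p_Z-r$. Hence $\Sigma=\f p_{Z,\C}$, and $R\to\cB$ is injective.

Let $\phi\in\C[\f q_\C]^{H_\C}$ be homogeneous of positive degree. By \eqref{nu}, the polynomial $\mu\mapsto\phi(\nu_g(\mu))$ on $\f a_{Z,\C}$ does not depend on $g\in\OO$. It satisfies a homogeneous integral equation over $\C[\bp]$. For a critical pair we have $\phi(\Ad(k)\lambda)=\phi(\nu_k(\lambda))$ and $\bp(\Ad(k)\lambda)=\bp(\lambda)$. So $\phi$ satisfies the same equation on $\Sigma=\f p_{Z,\C}$.

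Consequently, all such $\phi$ vanish at any $x\in\f p_{Z,\C}$ with $\bp(x)=0$. If $x$ is minimal, its $H_\C$-orbit is closed by \eqref{min}, and so $x=0$. Thus the fiber of $\operatorname{Spec}\cB\to\C^r$ over $0$ is a single point. The graded Nakayama lemma gives the finiteness.
\end{proof}

The following lemma says that the real maxima miss none of the complex points with the same $\cJ$-invariants.

\begin{lem}\label{lem:real}
Let $(\lambda,k)$ be critical. Let $x$ be a minimal vector such that $\phi(x)=\phi(\Ad(k)\lambda)$ for all $\phi\in\cJ$. Then $x=\Ad(k')\lambda$ for a critical pair $(\lambda,k')$.
\end{lem}

\begin{proof}
By \eqref{min}, both vectors have closed $H_\C$-orbits. These orbits have the same invariants, so they coincide. Fact \ref{fact:KN} gives $x=\Ad(uk)\lambda$ with $u\in H_u$. Hence
\[
x\in(\sqrt{-1}\f k+\f p)\cap\f p_{Z,\C}=\f p_Z .
\]
Write $x=\Ad(k')\lambda'$, with $k'\in K$ and $\lambda'\in\f a$ dominant. The dominant elements $\lambda$ and $\lambda'$ are $G_\C$-conjugate, hence equal. Finally, $k'\in ukL_\C\subset\OO$.
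\end{proof}

\section{Asymptotics of the regular families}\label{ch4}

In this chapter we describe $\cM$ as an $R$-module and compute the leading term of $\Phi_\delta(s)$ for large $s$.

\subsection{The symbol of $\cM$}\label{ss:symb}

Filter $\cU_E$ and $\cM$ by degree. We have $\f g=\f p_H\oplus\f p_Z\oplus\f k$. By the Poincar\'e--Birkhoff--Witt theorem, symmetrization gives an isomorphism
\[
U(\f h)\otimes_{U(\f k_H)}\bigl(S(\f p_Z)\otimes E\bigr)\xrightarrow{\ \sim\ }\cU_E .
\]
Taking coinvariants, we obtain
\[
\bM:=\operatorname{gr}\cM\simeq\bigl(\C[\f p_{Z,\C}]\otimes E\bigr)^{K_H}.
\]
Thus $\bM$ consists of the $K_H$-equivariant polynomial maps $\f p_{Z,\C}\to E$. An element of $U(\f g)^H$ acts on $\bM$ as multiplication by its symbol restricted to $\f p_{Z,\C}$.

Let $y_i\in R$ act on $\cM$ by the symmetrization of $p_i$, which lies in $Z(\f g)$. The module $\bM$ is finite and torsion-free over $\cB$, hence over $R$ by Proposition \ref{prop:fin}. It follows that
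\begin{equation}\label{tf}
\cM\text{ is a finite torsion-free }R\text{-module.}
\end{equation}

Choose homogeneous $\bar u_1,\dots,\bar u_d\in\bM$, of degrees $e_1,\dots,e_d$, that form a basis over $\Frac R$. Let $u_i\in\cU_E$ be their symmetrizations. The images of the $u_i$ in $\cM$ are independent over $R$, because their symbols are. The modules $\cM$ and $\bM$ have the same Hilbert function, hence the same rank. So there is a nonzero $b\in R$ with
\[
b\cM\subset\textstyle\bigoplus_iRu_i .
\]
The independence of the symbols also gives
\begin{equation}\label{deg}
\deg\textstyle\sum_ic_iu_i=\max_i\,(\deg c_i+e_i)\qquad(c_i\in R).
\end{equation}

For $y\in\C^r$, let $\cM_y$ and $\bM_y$ be the fibers at $y$. Let $\bar b$ be the top homogeneous part of $b$. The $u_i$ form a basis of $\cM_y$ if $b(y)\ne0$. The $\bar u_i$ form a basis of $\bM_y$ if $\bar b(y)\ne0$.

\subsection{The Laplace method}

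In the compact picture of $I(F,s)$, an element $X\in\f g$ acts as a fixed differential operator plus multiplication by $B(X,\Ad(k)s)$. Hence, if $u\in\cU_E$ has degree $e$ and symbol $\bar u\in\C[\f p_\C]\otimes E$, then
\begin{equation}\label{lead}
(w_\iota(s)u)(k)=\iota\bigl(k^{-1}\bar u(\Ad(k)s)\bigr)+(\text{terms of degree}<e\text{ in }s).
\end{equation}
For the same reason, $y_i$ acts on $I(F,s)$ by a scalar of the form $p_i(s)+(\text{terms of lower degree})$. For a datum $\delta$, these scalars define a finite surjective polynomial map $\bp_\delta\colon\f a_{Z,\C}\to\C^r$, and
\[
\Phi_\delta(s)\in(\cM_y)^*\qquad\text{for }y=\bp_\delta(s).
\]

\begin{lem}\label{lem:Lap}
Let $(\lambda,k)$ be critical, and let $\delta=(HkP,F,\ell,\iota)$ be a datum. Suppose $s_n=t_n\lambda+\sigma_n$, where $t_n\to+\infty$ and $\sigma_n$ converges. Then there are constants $c_n\ne0$, defined for large $n$, such that for every $i$
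\[
c_n^{-1}\,t_n^{-e_i}\,\Phi_\delta(s_n)(u_i)\longrightarrow
\ell\Bigl(k\,\iota\bigl(k^{-1}\bar u_i(\Ad(k)\lambda)\bigr)\Bigr).
\]
\end{lem}

\begin{proof}
Put $\Omega=HkP$. Choose $t_0$ so large that all coordinates of $t_0\lambda+\sigma_n$ have real part at least $1$. Then
\[
\bk_\Omega(s_n)=\bk_\Omega(t_0\lambda+\sigma_n)\cdot\mathbf 1_\Omega|f_\lambda|^{t_n-t_0}.
\]
The first factor converges uniformly on $K$ to a continuous function, which is a nonzero constant on $K_HkM$. By Lemma \ref{lem:crit}~(1), the probability measures proportional to $\mathbf 1_\Omega|f_\lambda|^{t_n-t_0}\,dk$ concentrate on $K_HkM$.

By \eqref{lead}, the functions $k'\mapsto t_n^{-e_i}\,\ell\bigl(k'\,(w_\iota(s_n)u_i)(k')\bigr)$ converge uniformly to
\[
k'\longmapsto\ell\Bigl(k'\,\iota\bigl(k'^{-1}\bar u_i(\Ad(k')\lambda)\bigr)\Bigr).
\]
Here $\bar u_i$ is extended to $\f p$ by orthogonal projection onto $\f p_Z$. The limit is left $K_H$-invariant and right $M$-invariant, so it is constant on $K_HkM$. Since $\beta(s_n)\ne0$ for large $n$, the lemma follows from \eqref{reg}.
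\end{proof}

\subsection{Invariant differential operators}

\begin{lem}\label{lem:D}
Let $\delta$ be a datum and $D\in U(\f g)^H$. There are $\gamma\in\f a_Z$, finitely many data $\delta_j$, and polynomials $c_j$ such that
\[
\beta(s-\gamma)\,\Phi_\delta(s)\circ D=\beta(s)\sum_jc_j(s)\,\Phi_{\delta_j}(s-\gamma).
\]
\end{lem}

\begin{proof}
Let $\mu$ be the $A$-weight of $F^N$. Consider the $E$-valued functions on $G$ that transform by $a^{-s-\mu-2\rho}m^{-1}$. The map $w_\iota(s)$ factors through this principal series, by the $(\f g,K)$-map that sends $v\in E$ to $k\mapsto k^{-1}v$. On this principal series, $\Phi_\delta(s)/\beta(s)$ is the pairing with the kernel $\phi_\delta\,\bk_\Omega(s)$, where $\phi_\delta(g):=\ell\circ g\circ\iota\in E^*$. By \eqref{PW}, the $\phi_\delta$ of weight $\mu$ span the space of regular maps $\phi\colon G_\C\to E^*$ with
\begin{equation}\label{eqv}
\phi(hgman)=a^\mu\,\phi(g)\circ m .
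\end{equation}

If all $\operatorname{Re}s_i$ are large, the kernel is of class $C^{\deg D}$, and we can transfer $D$ to it. The result is $\phi'(s)\,\bk_\Omega(s-\gamma)$, where $\gamma:=2\deg D\cdot\sum\gamma_i$ and $\phi'(s)$ is polynomial in $s$ and regular on $G_\C$. The transposed operator commutes with left translation by $H$ and right translation by $P$. So the coefficients of $\phi'(s)$ satisfy \eqref{eqv} with weight $\mu+\gamma$. This proves the identity for large $\operatorname{Re}s_i$, and it extends to all $s$ by analytic continuation.
\end{proof}

\section{Proof of Theorem \ref{thm:key}}\label{ch5}

We may assume $d>0$, since otherwise $\cM=0$. We treat generic parameters first.

\subsection{Generic parameters}

\begin{prop}\label{prop:gen}
There are a finite set $\Delta$ of data and a dense subset $Y\subset\{b\neq0\}$ of $\C^r$ such that, for each $y\in Y$, the forms $\Phi_\delta(s)$ with $\delta\in\Delta$ and $\bp_\delta(s)=y$ span $(\cM_y)^*$.
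\end{prop}

The fibers of $\bp$ in $\f p_{Z,\C}$ may contain minimal vectors that are not real, and the Laplace method does not see them. We separate them from the real ones by an invariant differential operator.

\begin{proof}
\emph{Step 1: choice of the data.}
By Lemma \ref{lem:prim}, there are a homogeneous $\phi\in\cJ$ of degree $n_0>0$ and a nonzero $c\in R$ with $c\cJ\subset R[\phi]$. (If $r=0$, take $\phi=0$ and $n_0=1$.) Extend $\phi$ to a homogeneous $H_\C$-invariant polynomial on $\f g_\C$, and let $D\in U(\f g)^H$ be its symmetrization. Let $c'\in R$ be as in Lemma \ref{lem:trace}.

Choose $\lambda\in\Lambda$ such that $\bp|_{\f a_{Z,\C}}$ has invertible differential at $\lambda$, and such that $\bar b\,c\,c'$ does not vanish at $y^0:=\bp(\lambda)$. Fix a critical pair $(\lambda,k_0)$, and put $x_0:=\Ad(k_0)\lambda$.

Take representatives $k$ of the finitely many double cosets $K_HkM$ with $(\lambda,k)$ critical. For each of them, Lemma \ref{lem:crit}~(3) provides finitely many data $(HkP,F,\ell,\iota)$ such that the forms $v\mapsto\ell(k\,\iota(v))$ separate the points of $E^{M_H}$. Let $\Delta_0$ be the set of all these data.

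\smallskip
\emph{Step 2: the common kernel.}
Let $Y_0\subset\C^r$ be the Zariski open set on which $b\ne0$ and over which all $\bp_\delta$ with $\delta\in\Delta_0$ are unramified. For $y\in Y_0$, let $\mathcal N_y\subset\cM_y$ be the common kernel of the forms
\begin{equation}\label{forms}
\Phi_\delta(s)\circ D^j\qquad(\delta\in\Delta_0,\ \bp_\delta(s)=y,\ 0\le j<d).
\end{equation}
It is $D$-stable by the Cayley--Hamilton theorem. Locally on $Y_0$, the forms \eqref{forms} are holomorphic in $y$. So $\mathcal N$ is a holomorphic subbundle over the complement $Y_1\subset Y_0$ of a proper analytic subset.

We claim that $\mathcal N=0$ on $Y_1$. Suppose the contrary.

Let $C(y,\tau)$ be the characteristic polynomial of $D$ on $\cM\otimes_R\Frac R$. Its coefficients lie in $R$, because $\cM$ is finite over the normal ring $R$. Let $C_1(y,\tau)$ be the characteristic polynomial of $D$ on $\mathcal N_y$. Its roots are among those of $C(y,\tau)$. Hence its coefficients are holomorphic on $Y_1$ and bounded by a polynomial in $|y|$. Apply Riemann's extension theorem across $Y_0\setminus Y_1$, and then across $\C^r\setminus Y_0$. By Liouville's theorem, $C_1$ is a polynomial. It is a monic factor of $C$ in $R[\tau]$ of positive degree in $\tau$.

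\smallskip
\emph{Step 3: eigenvalues at infinity.}
Write $bDu_i=\sum_ja_{ji}u_j$. By \eqref{deg}, we have $\deg a_{ji}\le\deg b+n_0+e_i-e_j$. The homogeneous parts of these degrees, divided by $\bar b$, form the matrix of $\phi$ in the basis $\bar u_i$.

Give $\tau$ the degree $n_0$. Then the top homogeneous part of $C$ is the characteristic polynomial of $\phi$ on $\bM\otimes_R\Frac R$. This space is a vector space over the field $\Frac\cB$, so that polynomial is a power of the minimal polynomial of $\phi$ over $\Frac R$. The top part $\bar C_1$ of $C_1$ is a monic factor of it, of positive degree in $\tau$. Therefore $\bar C_1$ is also a positive power of the minimal polynomial. In particular,
\begin{equation}\label{root}
\bar C_1(y^0,\phi(x_0))=0 .
\end{equation}

Choose $y^{(n)}\in Y_1$ with $|y^{(n)}_i-n^{d_i}y_i^0|\le1$ for all $i$. By \eqref{root}, $D$ has an eigenvalue $\tau_n$ on $\mathcal N_{y^{(n)}}$ with $n^{-n_0}\tau_n\to\phi(x_0)$. Write a corresponding eigenvector as
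\[
m_n=\sum_i\xi_{n,i}\,n^{-e_i}u_i\in\mathcal N_{y^{(n)}},\qquad\sum_i|\xi_{n,i}|^2=1 .
\]
After passing to a subsequence, $\xi_{n}\to\xi\ne0$. Put $\bar m:=\sum\xi_i\bar u_i$.

The matrix of $n^{-n_0}D$ on $\cM_{y^{(n)}}$, in the basis $n^{-e_i}u_i$, converges to the matrix of $\phi$ on $\bM_{y^0}$. Thus $(\phi-\phi(x_0))\bar m$ is zero in $\bM_{y^0}$. Evaluating at points, we get
\begin{equation}\label{van1}
\bar m(x)=0\qquad\text{if }x\in\f p_{Z,\C},\ \ \bp(x)=y^0,\ \ \phi(x)\ne\phi(x_0).
\end{equation}

\smallskip
\emph{Step 4: the real points.}
Let $\delta=(HkP,F,\ell,\iota)\in\Delta_0$, and let $p_{\delta,i}$ be the components of $\bp_\delta$. The map
\[
(\varepsilon,s)\longmapsto\bigl(\varepsilon^{d_i}p_{\delta,i}(s/\varepsilon)\bigr)_{i}
\]
is polynomial, and it equals $\bp(s)$ at $\varepsilon=0$. The implicit function theorem at $(0,\lambda)$ gives points $s_n=n\lambda+O(1)$ with $\bp_\delta(s_n)=y^{(n)}$. We have $\Phi_\delta(s_n)(m_n)=0$. Passing to a further subsequence and applying Lemma \ref{lem:Lap}, we obtain
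\[
\ell\Bigl(k\,\iota\bigl(k^{-1}\bar m(\Ad(k)\lambda)\bigr)\Bigr)=0 .
\]
Since $\bar m$ is $K_H$-equivariant, the vector $k^{-1}\bar m(\Ad(k)\lambda)$ lies in $E^{M_H}$. By the choice of $\Delta_0$, it is zero. Hence
\begin{equation}\label{van2}
\bar m(\Ad(k)\lambda)=0\qquad\text{for every critical pair }(\lambda,k).
\end{equation}

Now let $x$ be a minimal vector with $\bp(x)=y^0$. If $\phi(x)\ne\phi(x_0)$, then $\bar m(x)=0$ by \eqref{van1}. If $\phi(x)=\phi(x_0)$, then all of $\cJ$ agrees at $x$ and $x_0$, because $c(y^0)\ne0$. In that case $\bar m(x)=0$ by Lemma \ref{lem:real} and \eqref{van2}. Lemma \ref{lem:trace} now gives $\xi=0$, which is a contradiction. So $\mathcal N=0$ on $Y_1$.

\smallskip
\emph{Step 5: elimination of $D$.}
We have shown that the forms \eqref{forms} span $(\cM_y)^*$ for $y\in Y_1$. Apply Lemma \ref{lem:D} to each $\delta\in\Delta_0$ and each $D^j$ with $j<d$. Let $\Delta$ be the set of the resulting data. Remove from $Y_1$ the images under the $\bp_\delta$ of the finitely many sets $\{\beta(s-\gamma)=0\}$ that occur. These images are proper analytic subsets, so the remaining set $Y$ is dense.

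For $y\in Y$, each form \eqref{forms} is a linear combination of forms $\Phi_{\delta'}(s')$ with $\delta'\in\Delta$. All these forms are eigenvectors for $R$. Hence we may keep only the terms with $\bp_{\delta'}(s')=y$.
\end{proof}

\subsection{Arbitrary parameters}

We complete the proof of Theorem \ref{thm:key}, with $\Delta$ as in Proposition \ref{prop:gen}. A form as in the theorem is a finite sum of forms $\eta$, each of which kills $\f m^\kappa\cM$ for some $\kappa$ and the maximal ideal $\f m\subset R$ of some point $y\in\C^r$. It suffices to treat one such $\eta$.

Let $\mathcal O_y$ be the ring of germs of holomorphic functions at $y$, and put
\[
\mathcal W:=\bigoplus_{\delta\in\Delta}\ \bigoplus_{s_0\in\bp_\delta^{-1}(y)}\mathcal O_{s_0}.
\]
The maps $\bp_\delta$ are finite, so they make $\mathcal W$ a finite $\mathcal O_y$-module. The germs of the $\Phi_\delta$ define an $\mathcal O_y$-linear map
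\[
\Psi\colon\cM':=\cM\otimes_R\mathcal O_y\longrightarrow\mathcal W .
\]

This map is injective. Indeed, suppose $\Psi(m)=0$, and write $bm=\sum m_iu_i$ with $m_i\in\mathcal O_y$. For $y'$ near $y$, all points of $\bp_\delta^{-1}(y')$ lie near $\bp_\delta^{-1}(y)$. So $\sum m_i(y')u_i$ is killed by all $\Phi_\delta(s)$ with $\bp_\delta(s)=y'$. By Proposition \ref{prop:gen}, the $m_i$ vanish at all points of the dense set $Y$ near $y$. Thus $bm=0$. By \eqref{tf} and the flatness of $\mathcal O_y$ over $R$, we conclude that $m=0$.

By the Artin--Rees lemma, $\Psi^{-1}(\f m^{n}\mathcal W)\subset\f m^\kappa\cM'$ for large $n$. Since $\cM'/\f m^\kappa\cM'=\cM/\f m^\kappa\cM$, we can write $\eta=\tilde\eta\circ\Psi$ for a linear form $\tilde\eta$ on $\mathcal W/\f m^n\mathcal W$. The ideal $\f m^n\mathcal O_{s_0}$ contains a power of the maximal ideal of $\mathcal O_{s_0}$. Therefore $\tilde\eta$ is a finite linear combination of derivatives at the points $s_0$.

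This proves Theorem \ref{thm:key}, and with it Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}. \qed

\section{Appendix: two lemmas on graded algebras}

We prove the two auxiliary statements used in Chapter \ref{ch5}. By Proposition \ref{prop:fin}, $\cJ$ and $\cB$ are graded domains that are finite over $R$.

\begin{lem}\label{lem:prim}
Suppose $r\ge1$. There are a homogeneous $\phi\in\cJ$ of positive degree and a nonzero $c\in R$ such that $c\cJ\subset R[\phi]$.
\end{lem}

\begin{proof}
Let $g$ be the greatest common divisor of the degrees occurring in $\cJ$. All large multiples of $g$ occur. Let $x\in\Frac\cJ$ be a quotient of homogeneous elements with $\deg x=g$. Let $\psi_1,\dots,\psi_m$ be homogeneous generators of $\cJ$, of degrees $gn_1,\dots,gn_m$. Take a large $n\equiv g\bmod d_1$, and let $\mathbb K$ be the field generated by $R$ and the homogeneous component $\cJ_n$.

Each $\psi_i/x^{n_i}$ is a quotient of homogeneous elements of equal degree. Since $n$ is large, it is a quotient of elements of $\cJ_n$, and so lies in $\mathbb K$. Hence $\psi/x^{\deg\psi/g}\in\mathbb K$ for every homogeneous $\psi\in\cJ$. Applying this to $p_1$ and to a nonzero element of $\cJ_n$, we get $x^{d_1/g},x^{n/g}\in\mathbb K$. These exponents are coprime. Thus $x\in\mathbb K$, and $\mathbb K=\Frac\cJ$.

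It follows that distinct embeddings of $\Frac\cJ$ over $\Frac R$ into an algebraic closure differ on $\cJ_n$. So a general $\phi\in\cJ_n$ is a primitive element. Clearing denominators gives $c$.
\end{proof}

\begin{lem}\label{lem:trace}
There is a nonzero $c'\in R$ with the following property. Suppose $c'(y)\ne0$, $\xi\in\C^d$, and $\sum\xi_i\bar u_i$ vanishes at every minimal vector $x$ with $\bp(x)=y$. Then $\xi=0$.
\end{lem}

\begin{proof}
Put $\bM^\dagger:=(\C[\f p_{Z,\C}]\otimes E^*)^{K_H}$, and consider the natural pairing $\bM\times\bM^\dagger\to\cB$. For $\bar u\ne0$, the map $x\mapsto(\,\cdot\,,\bar u(\bar x))$ belongs to $\bM^\dagger$. Its pairing with $\bar u$ equals $\|\bar u\|^2$ on $\f p_Z$, and so is nonzero. The trace form of $\Frac\cB$ over $\Frac R$ is nondegenerate. Hence there are $u_1',\dots,u_d'\in\bM^\dagger$ with
\[
\det\bigl(\operatorname{Tr}\langle\bar u_i,u_j'\rangle\bigr)\ne0\quad\text{in }R .
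\]
Let $c'$ be a nonzero multiple of this determinant such that $\cB[1/c']$ is free over $R[1/c']$.

Every point of $\operatorname{Spec}\cB$ is represented by a minimal vector, by Fact \ref{fact:KN}. Under the hypothesis, $\sum_i\xi_i\langle\bar u_i,u'_j\rangle$ therefore vanishes on the fiber of $\operatorname{Spec}\cB$ over $y$. It is thus nilpotent in the fiber algebra $\cB_y$, and its trace vanishes at $y$. This holds for every $j$, so $\xi=0$.
\end{proof}

\end{document}
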